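\documentclass[11pt]{amsart}

\usepackage[T1]{fontenc}
\usepackage{hyperref}
\usepackage{geometry}
\usepackage{amsmath,amsfonts,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{propo}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{de}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Qb}{\overline{\mathbb{Q}}}
\newcommand{\GQ}{G_{\mathbb{Q}}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\B}{\mathcal{B}}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Mod}{Mod}
\DeclareMathOperator{\Push}{Push}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\title{Topological rigidity of line arrangements over number fields}
\author{Claude}
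\date{Autonomous unpublished manuscript}

\subjclass[2020]{32S22, 52C35, 14F35, 11G32, 57K20}

\begin{abstract}
We prove that the fundamental groups of complements of complex line arrangements
detect the whole absolute Galois group of $\QQ$. For every number field $K$ we
construct a line combinatorics whose realizations, up to projective equivalence,
are Galois conjugate and correspond to the complex embeddings of $K$. Two of them
have isomorphic groups only if the embeddings are equal or complex conjugate.
This follows from a rigidity theorem. Every arrangement $\A$ defined over $\Qb$ is
contained in an arrangement $\B$ such that any isomorphism from the group of $\B$
to the group of another arrangement descends to the group of $\A$, where it is
induced by a projective or antiprojective transformation. The main tool is a
reduction of the degree, by which the braid monodromy of finitely many lines
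controls that of the graph of a Belyi polynomial.
\end{abstract}
\maketitle

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section*{Introduction}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

Two complex line arrangements joined by a deformation with constant combinatorics
have the same topology, by a theorem of Randell~\cite{Ran}. The combinatorics alone
fixes the cohomology ring of the complement~\cite{OS}, but not its fundamental
group, as Rybnikov discovered~\cite{Ryb}; see \cite{AGV} for real examples. One
would like to know how much of the deformation class is remembered by the topology.
By Mn\"ev's universality theorem~\cite{Mne} there is a great deal to remember. In
particular, the deformation classes of a single combinatorics may be permuted like
the embeddings of any given number field.

Galois conjugate arrangements are especially hard to tell apart. Their groups have
the same finite quotients, and they also share their characteristic varieties and
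lower central series quotients, see~\cite{Suc}. Artal, Carmona, Cogolludo and
Marco~\cite{ACCM} used braid monodromy to separate the embeddings of two conjugate
arrangements over $\QQ(\sqrt5)$. Artal, Florens and Guerville-Ball\'e~\cite{AFG}
introduced a linking invariant with values in the roots of unity, with which
Guerville-Ball\'e~\cite{Gue16} separated four conjugates over the fifth cyclotomic
field. This example gave the first conjugate arrangements with non-isomorphic
groups~\cite{ACGM}, and triples were found later~\cite{Gue22}. These are particular
examples, all defined over abelian extensions of $\QQ$.

More is known for other classes of varieties. Following Serre's
example~\cite{Ser}, Bauer, Catanese and Grunewald~\cite{BCG} and Gonz\'alez-Diez and
Jaikin-Zapirain~\cite{GJ} showed that the absolute Galois group acts faithfully on
the components of the moduli space of surfaces of general type, and that this is
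reflected in their fundamental groups. L\"onne and Penegini~\cite{LP} deduced a
faithful action on equisingular strata of cuspidal plane curves. On the profinite
side, Pop and Topaz~\cite{PT} recovered $\Gal(\Qb/\QQ)$ from the pro-$\ell$
two-step nilpotent groups of arrangement complements. That result does not compare
the discrete groups of conjugate arrangements.

In this paper we treat line arrangements over all number fields. Let $\A$ be an
arrangement whose lines are defined over a number field $K$. Our main result,
Theorem~\ref{thm:main}, provides an arrangement $\B\supset\A$ which is determined by
its fundamental group, among all line arrangements, up to projective equivalence and
complex conjugation. Moreover, every isomorphism of groups is geometric on the
quotient given by $\A$. The realizations of the combinatorics of $\B$ correspond to
the embeddings of $K$, and for $\sigma,\tau\in\Gal(\Qb/\QQ)$ we obtain
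\[
\pi_1(\PP^2\setminus\sigma\B)\cong\pi_1(\PP^2\setminus\tau\B)
\iff \sigma|_K=\tau|_K\ \text{ or }\ \sigma|_K=\overline{\tau|_K}.
\]
Hence \emph{every element of $\Gal(\Qb/\QQ)$, other than the identity and complex
conjugation, changes the fundamental group of some line arrangement}
(Corollary~\ref{cor:faithful}).

The second contribution is the method. A Belyi polynomial is determined by the
topology of its covering, so the monodromy of its graph, together with two
horizontal lines, pins down algebraic numbers. However, this graph has large degree
and cannot be part of an arrangement. We prove that it does not need to be. If the
monodromy groups of a suitable finite family of lines and of a Galois conjugate
family are matched by a homeomorphism, then the same homeomorphism matches the
monodromies of any prescribed family of polynomial graphs (Theorem~\ref{thm:degree}).
The proof lowers the degree one unit at a time, by deforming the graphs linearly in
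an auxiliary variable and exchanging the roles of the variables.

The other ingredients have a history. The use of vertical lines to make a
non-generic braid monodromy topologically invariant comes from~\cite{ACC,ACCM}.
Multiple points are recognized through resonance varieties, as in~\cite{Mar,ACGM}.
Arithmetic is encoded by von Staudt's constructions, as in~\cite{Mne}. The last step
is a form of the faithfulness of the Galois action on plane trees, due to
Lenstra~\cite{Sch}; dessins d'enfants were applied to Zariski tuples of curves by
Degtyarev~\cite{Deg}. Our arrangements can in principle be written down, but they
have a very large number of lines.

In \S\ref{sec:families} we introduce polynomial families and their monodromy. In
\S\ref{sec:rigidity} we state the main result, reduce it to two statements, and
derive its consequences. The first of these statements, on isomorphisms of
fundamental groups, is proved in \S\ref{sec:groups}. The second is proved in
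\S\ref{sec:degree} by the reduction of the degree. Finally, \S\ref{sec:example}
illustrates the construction.

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Polynomial families}\label{sec:families}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

\subsection{Arrangements}\mbox{}

We view $\Qb$ inside $\CC$. The group $\GQ=\Gal(\Qb/\QQ)$ acts on polynomials and on
lines through their coefficients, and $\kappa\in\GQ$ denotes complex conjugation. An
\emph{arrangement} $\A$ is a finite unordered set of lines in the complex projective
plane $\PP^2$, and $M_\A$ is the complement of their union. Its \emph{combinatorics}
is the incidence relation between its lines and its multiple points. An
\emph{antiprojective} transformation is the composition of a projective
transformation with the complex conjugation of $\PP^2$.

We fix affine coordinates $(x,y)$. The line at infinity is $\ell_\infty$, and
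$p_\infty\in\ell_\infty$ is the common point of the vertical lines.

\begin{de}
A \emph{family} is a finite set $F\subset\CC[x]$; numbers are regarded as constant
polynomials. We denote by $\Sigma_F$ the set of roots of the differences $f-g$, for
$f\ne g$ in $F$, and we set $F(u)=\{f(u)\mid f\in F\}$. The \emph{degree} of $F$ is
the largest degree of its elements. The family is \emph{linear} if its degree is at
most $1$, and \emph{algebraic} if $F\subset\Qb[x]$. It is \emph{isotrivial} if all
the differences $f-g$ are scalar multiples of one polynomial.
\end{de}

\begin{de}
Let $F$ be a linear family. The arrangement $\A_F$ consists of the graphs $y=f(x)$
for $f\in F$, the vertical lines $x=s$ for $s\in\Sigma_F$, and $\ell_\infty$. For
$f\ne g$ in $F$, we write $s(f,g)\in\CC\cup\{\infty\}$ for the abscissa of the
intersection point of their graphs.
\end{de}

The arrangement $\A_F$ is supersolvable, since every multiple point lies on one of
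its lines through $p_\infty$. In a linear family, $(f_1-f_2)/(f_3-f_4)$ is constant
if and only if $s(f_1,f_2)=s(f_3,f_4)$.

\subsection{Monodromy}\mbox{}

For a finite set $T\subset\CC$, let $\Mod(T)$ be the group of orientation-preserving
homeomorphisms of $\CC$ fixing $T$ pointwise, up to isotopy relative to $T$. It is
the pure mapping class group of the sphere with marked points $T\cup\{\infty\}$. A
homeomorphism $h$ of the sphere taking $T\cup\{\infty\}$ to $T'\cup\{\infty\}$ induces
an isomorphism
\[
h_\sharp:\Mod(T)\to\Mod(T'),\qquad \psi\mapsto h\psi h^{-1}.
\]
A \emph{peripheral class} of $\pi_1(\CC\setminus T)$ is the conjugacy class of a
small loop, with either orientation, around a point of $T\cup\{\infty\}$. Paths are
composed from right to left.

Consider a configuration of distinct points of $\CC$ depending continuously on a
parameter. By isotopy extension, a path $\delta$ in the parameter space defines a
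homeomorphism $\tr_\delta$ of $\CC$, the \emph{transport}, which takes the initial
configuration to the final one. It is well defined up to isotopy relative to the
initial configuration. On loops, transport defines the \emph{monodromy}
homomorphism. In particular, for a family $F$, a finite set $S\supset\Sigma_F$ and
$u\notin S$, we have
\[
\rho_F:\pi_1(\CC\setminus S,u)\longrightarrow\Mod(F(u)).
\]
Its image $\Gamma_F(u)$ does not depend on $S$, and it is trivial if $F$ is
isotrivial. We have $\rho_F(\delta\gamma\delta^{-1})=(\tr_\delta)_\sharp\rho_F(\gamma)$.
These constructions commute with forgetting marked points, that is, with passing to
a subfamily.

We will use the following standard facts; see~\cite{FM} for mapping class groups.

\begin{enumerate}
\item[(M1)] The group $\Mod(T)$ is torsion-free, and trivial if $\#T\le2$. For
$\#T\ge2$ it embeds in the outer automorphism group of $\pi_1(\CC\setminus T)$. An
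isomorphism $\pi_1(\CC\setminus T)\to\pi_1(\CC\setminus T')$ which matches the
peripheral classes is induced by a homeomorphism of the sphere taking
$T\cup\{\infty\}$ to $T'\cup\{\infty\}$ (Dehn--Nielsen--Baer).

\item[(M2)] The space $Y_{F,S}=\{(x,y)\mid x\notin S,\ y\notin F(x)\}$ fibers over
$\CC\setminus S$. This gives an exact sequence
\[
1\to N_F\to\pi_1(Y_{F,S})\to\pi_1(\CC\setminus S,u)\to1,\qquad
N_F=\pi_1(\CC\setminus F(u)),
\]
with outer action $\rho_F$. If $w\notin F$ is a polynomial and
$S\supset\Sigma_{F\cup\{w\}}$, the graph of $w$ is a section. It splits the sequence,
and the resulting action on $\pi_1(\CC\setminus F(u),w(u))$ is that of
$\rho_{F\cup\{w\}}$. If $F$ is linear, then $M_{\A_F}=Y_{F,\Sigma_F}$.

\item[(M3)] The monodromy of the family $\{x\}\cup T$ is the point-pushing map
\[
\Push:\pi_1(\CC\setminus T,u)\to\Mod(T\cup\{u\}).
\]
It is injective if $\#T\ge2$, and $h_\sharp\circ\Push=\Push\circ h_*$ for every
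homeomorphism $h$ of $\CC$.

\item[(M4)] The pure mapping class group of a sphere with four marked points is
$\pi_1(\CC\setminus\{0,1\})$. If we keep only four elements of $F\cup\{\infty\}$,
then $\rho_F$ becomes the map induced by their cross-ratio. Its image is therefore
trivial if this cross-ratio is a constant function, and of finite index otherwise.

\item[(M5)] The group $\Mod(T)$ is the quotient of the pure braid group by its
center. The difference of the linking numbers of two pairs of strands is thus a
homomorphism $\Mod(T)\to\ZZ$. It is preserved by $h_\sharp$ when $h$ is an
orientation-preserving homeomorphism of $\CC$. For the pairs $\{f_1,f_2\}$ and
$\{f_3,f_4\}$, its value on $\rho_F(\gamma)$ is the winding number of
$(f_1-f_2)/(f_3-f_4)$ along $\gamma$. So it vanishes on $\Gamma_F(u)$ if and only if
this quotient is constant.

\item[(M6)] Let $\#T\ge3$. An infinite subgroup of $\Mod(T)$ which preserves no
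non-empty system of disjoint essential simple closed curves, up to isotopy, contains
a pseudo-Anosov element~\cite{Iva}. A pseudo-Anosov element has a virtually cyclic
centralizer, and the only non-trivial conjugacy classes of $\pi_1(\CC\setminus T)$
that it fixes are the powers of peripheral classes.
\end{enumerate}

\subsection{Irreducibility}\mbox{}

The next lemma is a well-known property of non-isotrivial holomorphic families. In
our setting it has a short proof.

\begin{lem}\label{lem:irr}
Let $F$ be a non-isotrivial family, $u\notin\Sigma_F$ and $\Gamma=\Gamma_F(u)$.
\begin{enumerate}
\item The centralizer of $\Gamma$ in $\Mod(F(u))$ is trivial.
\item The non-trivial conjugacy classes of $N_F$ fixed by $\Gamma$ are exactly the
powers of peripheral classes.
\end{enumerate}
\end{lem}

\begin{proof}
Some quotient $(f_1-f_2)/(f_1-f_3)$ is non-constant. By (M4), $\Gamma$ maps onto a
non-abelian free group, so it is not virtually cyclic.

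Suppose that $\Gamma$ preserves a system of disjoint essential curves. Two disjoint
non-isotopic curves define different partitions of the marked points, so $\Gamma$
fixes each curve. One of them bounds a disk of $\CC$ which meets $F(u)$ in $I(u)$,
where $I\subsetneq F$ and $\#I\ge2$. Let $f_1\ne f_2$ be in $I$ and $g\in F\setminus I$.
If we keep only $f_1,f_2,g,\infty$, the image of $\Gamma$ fixes an essential curve on
a sphere with four marked points, so it is cyclic. By (M4), the polynomials $f_1-g$,
$f_2-g$ and $f_1-f_2$ are proportional. Fixing $f_1$ and varying $f_2$ and $g$, we
see that all the differences $f_1-f$, with $f\in F$, are proportional. Then $F$ is
isotrivial, a contradiction.

By (M6), $\Gamma$ contains a pseudo-Anosov element $\psi$, and (2) follows. If
$\psi'\ne1$ centralizes $\Gamma$, then it is an element of infinite order in the
centralizer of $\psi$. Hence a power of $\psi'$ is a non-zero power of $\psi$. This
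pseudo-Anosov element is centralized by $\Gamma$, so $\Gamma$ is virtually cyclic,
which is false.
\end{proof}

\subsection{Realizations and conjugacies}\mbox{}

\begin{de}
Let $F$ be a linear family containing $0,1,x$. A \emph{normalized realization} of $F$
is a bijection $f\mapsto f'$ onto a linear family $F'$ such that $0'=0$, $1'=1$,
$x'=x$ and
\begin{equation}\label{eq:comb}
s(f_1,f_2)=s(f_3,f_4)\iff s(f_1',f_2')=s(f_3',f_4')
\end{equation}
whenever $f_1\ne f_2$ and $f_3\ne f_4$. An algebraic linear family is
\emph{Galois-rigid} if each of its normalized realizations has the form
$f\mapsto\sigma f$ with $\sigma\in\GQ$.
\end{de}

The conjugates of a Galois-rigid family are Galois-rigid. The next notion is the
topological counterpart of a realization.

\begin{de}\label{def:conj}
Let $L$ be an algebraic linear family containing $x$, and $\sigma\in\GQ$. A
\emph{$\sigma$-conjugacy} of $L$ is an orientation-preserving homeomorphism $h$ of
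$\CC$ such that, for some $b\notin\Sigma_L$ and $b'=h(b)\notin\Sigma_{\sigma L}$,
\[
h(f(b))=(\sigma f)(b')\ \text{ for all } f\in L,
\qquad\text{and}\qquad h_\sharp\bigl(\Gamma_L(b)\bigr)=\Gamma_{\sigma L}(b').
\]
\end{de}

Note that $h(t)=\sigma t$ for each constant $t\in L$. By forgetting marked points,
$h$ is also a $\sigma$-conjugacy of every subfamily of $L$ containing $x$.

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Rigidity}\label{sec:rigidity}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

If $\A\subset\B$, the inclusion $M_\B\subset M_\A$ induces an epimorphism of
fundamental groups. When base points are omitted, homomorphisms are compared up to
conjugation.

\begin{thm}[Main result]\label{thm:main}
Let $K\subset\Qb$ be a number field and $\A$ an arrangement whose lines are defined
over $K$. There is a supersolvable arrangement $\B\supset\A$, with lines defined over
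$\Qb$, which has the following properties for all $\sigma,\tau\in\GQ$.
\begin{enumerate}
\item If $\sigma|_K=\tau|_K$ then $\sigma\B=\tau\B$; otherwise $\sigma\B$ and $\tau\B$
are not projectively equivalent. Every arrangement with the combinatorics of $\B$ is
projectively equivalent to a conjugate of $\B$.
\item Let $\B'$ be any complex line arrangement and
$\Phi:\pi_1(M_{\sigma\B})\to\pi_1(M_{\B'})$ any isomorphism. There is a projective or
antiprojective transformation $\alpha$ such that $\alpha(\sigma\B)=\B'$ and $\Phi$
descends to the isomorphism
\[
\alpha_*:\pi_1(M_{\sigma\A})\longrightarrow\pi_1(M_{\alpha(\sigma\A)}).
\]
\end{enumerate}
\end{thm}

The proof rests on the next two statements, which are established in
\S\ref{sec:groups} and \S\ref{sec:degree}. The first turns an abstract isomorphism
into a homeomorphism between fibers.

\begin{propo}\label{prop:groups}
Let $F$ be a linear family containing $0,1,2,x,x+1,x+2$. Let $\B'$ be any
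arrangement and $\Phi:\pi_1(M_{\A_F})\to\pi_1(M_{\B'})$ an isomorphism. There are a
normalized realization $F\to F'$ and a projective or antiprojective transformation
$\alpha$ with $\alpha(\A_{F'})=\B'$, such that $\Psi=\alpha_*^{-1}\circ\Phi$ has the
following properties. Here the base points lie over $b\notin\Sigma_F$ and
$b'\notin\Sigma_{F'}$.
\begin{enumerate}
\item The isomorphism $\Psi$ maps $N_F$ onto $N_{F'}$. Up to an inner automorphism of
$N_{F'}$, its restriction is induced by an orientation-preserving homeomorphism $h$
of $\CC$ with $h(f(b))=f'(b')$ for all $f\in F$.
\item The induced isomorphism
$\varphi:\pi_1(\CC\setminus\Sigma_F,b)\to\pi_1(\CC\setminus\Sigma_{F'},b')$ satisfies
$\rho_{F'}\circ\varphi=h_\sharp\circ\rho_F$.
\end{enumerate}
\end{propo}

The second is the core of the paper.

\begin{thm}\label{thm:force}
Let $T\subset\Qb$ be a finite set containing $0$ and $1$. There is an algebraic
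linear family $L$ containing $x$ with the following property. If $\sigma\in\GQ$ and
$h$ is a $\sigma$-conjugacy of $L$, then $\sigma$ and $h$ fix $T$ pointwise, and $h$
is isotopic to the identity relative to $T$.
\end{thm}

We also need a version of von Staudt's constructions.

\begin{lem}\label{lem:staudt}
Let $F_1$ be an algebraic linear family and $\lambda\in\Qb$. There is a Galois-rigid
family $F$ such that, for all $\sigma,\tau\in\GQ$:
\begin{enumerate}
\item $F$ contains $0,1,2,x,x+1,x+2$ and all the conjugates of the elements of $F_1$;
\item $\sigma F=\tau F$ if and only if $\sigma\lambda=\tau\lambda$;
\item a projective transformation taking $\A_{\sigma F}$ to $\A_{\tau F}$ is the
identity.
\end{enumerate}
\end{lem}

\begin{proof}
Consider a normalized realization of any linear family. Since $s(0,1)=\infty$,
parallel graphs go to parallel graphs, and constants go to constants. If $f$ and the
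constants $t$ and $f(t)$ belong to the family, then
\begin{equation}\label{eq:eval}
f'(t')=f(t)'.
\end{equation}
This is clear for constant $f$, and otherwise it follows from $s(f,f(t))=s(x,t)$.

Let $T_0\subset\Qb$ be a finite $\GQ$-stable set containing $0,1,2,\lambda$ and the
values $f(0),f(1)$ for $f\in F_1$. Choose a finite set of defining relations for the
ring $\ZZ[T_0]$ in the generators $T_0$. Write each one as an equality between
polynomials with non-negative integer coefficients, and evaluate both sides by
successive additions and multiplications. Let $T$ consist of $T_0$, all the
intermediate results, and their conjugates. Every element of $T$ is then reached
from $T_0$ by additions and multiplications performed inside $T$. Let $F_2$ be the
$\GQ$-stable family formed by the conjugates of the elements of $F_1$ and by the
polynomials $t$, $x+t$, $tx$, for $t\in T$.

In a normalized realization of $F_2$, parallelism and \eqref{eq:eval} at $0$ and $1$
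give $(x+t)'=x+t'$ and $(tx)'=t'x$. By \eqref{eq:eval} again, $t\mapsto t'$ respects
the sums and products which stay in $T$. It therefore respects the chosen relations
and defines a ring homomorphism $\ZZ[T_0]\to\CC$. This homomorphism extends to the
field $\QQ[T_0]$, so it is the restriction of some $\sigma\in\GQ$. Then $t'=\sigma t$
on $T$, and $f'=\sigma f$ on $F_2$ by \eqref{eq:eval}. Thus $F_2$ is Galois-rigid.

Put $r=\#F_2+5$. With $n$ ranging over integers, let
\[
F_3=F_2\cup\{n\mid |n|\le4r\}\cup\{nx\mid |n|\le3r\}\cup\{1+n(x-1)\mid |n|\le2r\}.
\]
Choose an integer $n_0$ with $|n_0|\le4r$ such that $f_0=\lambda+(n_0-\lambda)x$ is
not in $F_2$, and set $F=F_3\cup\{f_0\}$. In a normalized realization of $F$, the
integer constants are fixed, by \eqref{eq:eval} applied to $x+1$. The other new
polynomials are determined by their values at $0$ and $1$, which are constants of
$F$. So $F$ is Galois-rigid, and (1) holds. The family $F_3$ is $\GQ$-stable, and
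$f_0\notin F_3$ unless $\lambda\in\QQ$; this gives (2).

The set $\Sigma_{\sigma F}$ contains $n$ and $n/2$ for $|n|\le4r$, so $p_\infty$ has
multiplicity greater than $12r$ in $\A_{\sigma F}$. The three pencils added to $F_2$
are centered at the point at infinity of the $x$-axis, at $(0,0)$ and at $(1,1)$.
The multiplicities of these points lie in $(8r,9r]$, $(6r,7r]$ and $(4r,5r]$
respectively, and any other point has multiplicity at most $r$. A transformation as
in (3) thus fixes four points in general position.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
After a rational change of coordinates, no line of $\A$ contains $p_\infty$. Let
$F_0\subset K[x]$ consist of $0,1,x$ and the polynomials whose graphs are the lines
of $\A$. Write $K=\QQ(\lambda)$, and let $T$ be the set of all conjugates of the
elements of $\{\lambda\}\cup\Sigma_{F_0}$. Let $L$ be given by
Theorem~\ref{thm:force}. Apply Lemma~\ref{lem:staudt} to $F_1=F_0\cup L\cup T$ and
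$\lambda$, and set $\B=\A_F$. Note that $\sigma\B=\A_{\sigma F}$ and
$\sigma F\supset F_1$ for every $\sigma$.

The first assertion of (1) follows from the lemma. Take an arrangement with the
combinatorics of $\B$. After a projective transformation, the point corresponding to
$p_\infty$ is $p_\infty$, and the lines corresponding to the graphs of $0,1,x$ are
these graphs. The equality $s(f_1,f_2)=s(f_3,f_4)$ says that two multiple points lie
on the same line of $\B$ through $p_\infty$. Hence the lines not containing
$p_\infty$ form a normalized realization $\sigma F$ of $F$. They determine the lines
through $p_\infty$, so the arrangement is $\sigma\B$.

To prove (2), put $E=\sigma F$ and $E_0=\sigma F_0$, and apply
Proposition~\ref{prop:groups} to $E$. Since $E$ is Galois-rigid, the realization
obtained is $f\mapsto\tau f$ for some $\tau\in\GQ$. The homeomorphism $h$ is then a
$\tau$-conjugacy of $E$, hence of $L$. So $\tau$ fixes $T$, and $h$ is isotopic to
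the identity relative to $T$. In particular $\tau\sigma\lambda=\sigma\lambda$.
Therefore $\tau E=E$, so that $\B'=\alpha(\sigma\B)$, and $\tau$ fixes every element
of $E_0$.

It remains to show that $j\circ\Psi=j$ up to conjugation, where
$j:\pi_1(M_{\A_E})\to\pi_1(M_{\A_{E_0}})$ is the natural epimorphism. This suffices
because $\sigma\A\subset\A_{E_0}$. Let $S=\Sigma_{E_0}$, so that
$\{0,1\}\subset S\subset T\subset E$. In the identity
$\rho_{E}\circ\varphi=h_\sharp\circ\rho_E$, keep only the subfamily $\{x\}\cup S$. By
(M3), $\varphi$ descends to
$h_*:\pi_1(\CC\setminus S,b)\to\pi_1(\CC\setminus S,b')$. An isotopy from the
identity to $h$ relative to $S$ moves $b$ along a path $\delta$, and
$h_*\gamma=\delta\gamma\delta^{-1}$. Keeping now only $E_0$, we get
\[
h_\sharp\rho_{E_0}(\gamma)=\rho_{E_0}(\delta\gamma\delta^{-1})
=(\tr_\delta)_\sharp\rho_{E_0}(\gamma)
\]
for all $\gamma$. By Lemma~\ref{lem:irr}, $h$ is isotopic to $\tr_\delta$ relative to
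$E_0(b)$.

Identify the fundamental groups of $M_{\A_{E_0}}$ at the two base points along a
lift of $\delta$. Then $j$ and $j\circ\Psi$ have the same projection to
$\pi_1(\CC\setminus S,b)$. After conjugating by an element of $N_{E_0}$, they also
agree on $N_E$. For any $\omega$, the element $j(\omega)^{-1}j(\Psi(\omega))$ thus
lies in $N_{E_0}$ and centralizes $j(N_E)=N_{E_0}$. This group is free and
non-abelian, so the element is trivial.
\end{proof}

\begin{cor}\label{cor:places}
For $\B$ as in Theorem~\ref{thm:main}, the groups $\pi_1(M_{\sigma\B})$ and
$\pi_1(M_{\tau\B})$ are isomorphic if and only if $\sigma|_K=\tau|_K$ or
$\sigma|_K=\kappa\tau|_K$. Thus the isomorphism classes of groups arising from the
combinatorics of $\B$ are in bijection with the archimedean places of $K$.
\end{cor}

\begin{proof}
If the groups are isomorphic, part (2) of the theorem shows that $\sigma\B$ is
projectively equivalent to $\tau\B$ or to $\kappa\tau\B$, and part (1) applies.
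Conversely, equal or complex conjugate arrangements have homeomorphic complements.
\end{proof}

\begin{cor}\label{cor:faithful}
Let $\sigma\in\GQ\setminus\{1,\kappa\}$. There is a line arrangement $\B$ over $\Qb$
such that $\pi_1(M_\B)\not\cong\pi_1(M_{\sigma\B})$. It can be chosen to contain any
given arrangement defined over $\Qb$.
\end{cor}

\begin{proof}
The vector space $\Qb$ is not the union of the proper subspaces $\ker(\sigma-1)$ and
$\ker(\sigma-\kappa)$. Choose $\lambda$ outside both, and a number field $K\ni\lambda$
over which the given lines are defined. Then apply Corollary~\ref{cor:places}.
\end{proof}

For the oriented topological type studied in~\cite{AFG}, complex conjugation is
detected as well.

\begin{cor}
In Theorem~\ref{thm:main}, suppose that $\#\A\ge3$. There is a homeomorphism of
$\PP^2$ taking $\sigma\B$ to $\tau\B$ and preserving the orientations of the lines if
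and only if $\sigma|_K=\tau|_K$.
\end{cor}

\begin{proof}
Every homeomorphism of $\PP^2$ preserves its orientation. So a homeomorphism as in
the statement induces an isomorphism $\Phi$ which, in homology, takes meridians to
meridians. An antiprojective transformation takes meridians to opposites of
meridians. In $H_1(M_{\alpha(\sigma\A)})=\ZZ^{\#\A}/(1,\dots,1)$, the opposite of a
meridian is neither zero nor a meridian. Hence the transformation $\alpha$ attached
to $\Phi$ is projective, and $\sigma|_K=\tau|_K$. The converse is clear.
\end{proof}

\begin{rmk}
The groups $\pi_1(M_{\sigma\B})$ are semidirect products of two free groups, and they
all have the same profinite completion, the \'etale fundamental group. In
Theorem~\ref{thm:main} we do not claim that $\Phi=\alpha_*$ on the whole of
$\pi_1(M_{\sigma\B})$, since we do not control the action of $\Phi$ on the meridians of
the auxiliary lines.
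\end{rmk}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Fundamental groups}\label{sec:groups}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

This section is devoted to Proposition~\ref{prop:groups}. Cohomology is taken with
complex coefficients.

Let $M$ be the complement of a line arrangement. The algebra $H^*(M)$ is generated in
degree one~\cite{OS} and vanishes above degree two. As $H^2(\pi_1(M))\to H^2(M)$ is
injective, it is an isomorphism. Hence $H^*(M)$ is determined by the group. For a
point $p$ of multiplicity $n\ge3$, the projection from $p$ maps $M$ to a sphere with
$n$ punctures. Let $V_p\subset H^1(M)$ be the pull-back of its first cohomology
group. It has dimension $n-1$, the cup product vanishes on it, and $V_p\cap V_q=0$ for
$p\ne q$. We use the following fact.

\begin{thm}[\cite{FY,Yuz}]\label{thm:res}
A subspace of $H^1(M)$ of dimension at least $4$ on which the cup product vanishes is
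contained in some $V_p$.
\end{thm}

Indeed, such a subspace lies in a component of the first resonance variety. The
components other than the $V_p$ come from multinets~\cite{FY}, and they have
dimension at most $3$ by~\cite{Yuz}.

\begin{lem}\label{lem:cross}
If four distinct polynomials of degree at most $1$ have constant cross-ratio, their
graphs are concurrent in $\PP^2$.
\end{lem}

\begin{proof}
Write $s_{ij}=s(f_i,f_j)$. The products $(f_1-f_2)(f_3-f_4)$, $(f_1-f_3)(f_2-f_4)$ and
$(f_1-f_4)(f_2-f_3)$ are proportional. Thus
$\{s_{12},s_{34}\}=\{s_{13},s_{24}\}=\{s_{14},s_{23}\}$, counting multiplicities. So
$s_{12}$ equals $s_{13}$ or $s_{24}$, and three of the graphs are concurrent. After
renumbering, $s_{12}=s_{13}=s_{23}$. Then $s_{14}=s_{24}$, and the fourth graph passes
through the same point.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:groups}]
Let $m=\#F$ and $k=\#\Sigma_F$. Since $\Sigma_F\supset\{0,\pm1,\pm2\}$, we have
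$k\ge5$. The changes of coordinates made below, including a possible complex
conjugation, make up the transformation $\alpha$.

\smallskip
\emph{Step 1: the fibration.} The subspace $V_{p_\infty}\subset H^1(M_{\A_F})$ has
dimension $k$. By Theorem~\ref{thm:res}, applied to both arrangements, $\Phi$
identifies it with $V_{p'}$ for a point $p'$ of multiplicity $k+1$ in $\B'$. Comparing
first Betti numbers, exactly $m$ lines of $\B'$ do not contain $p'$. Choose
coordinates in which $p'=p_\infty$ and $\ell_\infty\in\B'$. Then $\B'$ consists of
$\ell_\infty$, of the vertical lines over a set $S'$ with $k$ elements, and of the
graphs of a linear family $F'$ with $m$ elements. The projection to the $x$-axis gives
\[
\chi(M_{\B'})=(1-k)(1-m)+\sum_{s\in\Sigma_{F'}\setminus S'}\bigl(m-\#F'(s)\bigr).
\]
Each term of the sum is positive, and $\chi(M_{\B'})=\chi(M_{\A_F})=(1-k)(1-m)$. Hence
$\Sigma_{F'}\subset S'$ and $M_{\B'}=Y_{F',S'}$.

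The image of $\Phi(N_F)$ in the free group $\pi_1(\CC\setminus S')$ is a finitely
generated normal subgroup, so it is trivial or of finite index. All the classes in
$V_{p'}$ vanish on it, so it is trivial. Thus $\Phi(N_F)\subset N_{F'}$, and equality
holds by symmetry. Let $\varphi$ be the induced isomorphism between the fundamental
groups of the bases.

\smallskip
\emph{Step 2: the fiber.} The isomorphism $N_F\to N_{F'}$ matches the conjugacy
classes which are fixed by the monodromy. The family $F$ is not isotrivial, so by
Lemma~\ref{lem:irr} some classes are not fixed. Hence $F'$ is not isotrivial either.
On both sides, the peripheral classes are then the non-trivial fixed classes which
are not proper powers. By (M1), the isomorphism $N_F\to N_{F'}$ is induced by a
homeomorphism $h$ of the sphere taking $F(b)\cup\{\infty\}$ to $F'(b')\cup\{\infty\}$.
By (M1) and (M2),
\begin{equation}\label{eq:equiv}
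\rho_{F'}\circ\varphi=h_\sharp\circ\rho_F.
\end{equation}

\smallskip
\emph{Step 3: the point at infinity.} We regard $h$ as a bijection
$F\cup\{\infty\}\to F'\cup\{\infty\}$. By \eqref{eq:equiv} and (M4), it matches the
quadruples with constant cross-ratio. Suppose that $h(f)=\infty$ for some $f\in F$.

The quadruple $Q=\{\infty,0,1,2\}$ has constant cross-ratio. If $f\notin Q$, then
$h(Q)$ consists of four polynomials whose graphs are concurrent, by
Lemma~\ref{lem:cross}. So $\{h(\infty),h(0),h(1),\infty\}$ has constant cross-ratio.
The same is then true of $\{\infty,0,1,f\}$, which means that $f$ is constant. If
$f\in Q$, it is constant too. The same argument with $\{\infty,x,x+1,x+2\}$ shows that
$f-x$ is constant, a contradiction.

Hence $h(\infty)=\infty$, and $h$ defines a bijection $f\mapsto f'$ from $F$ to $F'$.
Replacing $\B'$ by its complex conjugate if necessary, we may assume that $h$
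preserves the orientation.

\smallskip
\emph{Step 4: normalization.} By \eqref{eq:equiv} and (M5), the bijection
$f\mapsto f'$ satisfies \eqref{eq:comb}. The function $s$ takes $k+1$ values on pairs
of elements of $F$, because $s(0,1)=\infty$. The same holds for $F'$, so these values
exhaust $S'\cup\{\infty\}$. Thus $\B'$ consists of the graphs of $F'$ and the lines
joining $p_\infty$ to their intersection points.

The graphs of $0',1',x'$ are not concurrent, by \eqref{eq:comb}. Hence a projective
transformation fixing $p_\infty$ takes them to the graphs of $0,1,x$. It preserves
the above description of $\B'$, and it maps fibers to fibers by affine maps. In the
new coordinates $\B'=\A_{F'}$, the realization is normalized, and the conclusions of
Steps 1--3 remain valid.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Reduction of the degree}\label{sec:degree}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

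We now prove Theorem~\ref{thm:force}. All the families in this section are
algebraic.

\subsection{Compatibility}\mbox{}

We consider pairs $(\sigma,h)$, where $\sigma\in\GQ$ and $h$ is an
orientation-preserving homeomorphism of $\CC$.

\begin{de}
A property of pairs $(\sigma,h)$ is \emph{forced} if there is a linear family $L$
containing $x$ such that the property holds whenever $h$ is a $\sigma$-conjugacy
of~$L$.
\end{de}

The family $L$ depends neither on $\sigma$ nor on $h$. A finite conjunction of forced
properties is forced, as one sees by taking the union of the families. For a finite
set $S\subset\Qb$, the property that $h$ agrees with $\sigma$ on $S$ is forced by
$\{x\}\cup S$.

\begin{de}
The pair $(\sigma,h)$ is \emph{compatible} with a family $F$ at
$u\in\Qb\setminus\Sigma_F$ if $h$ agrees with $\sigma$ on $\Sigma_F\cup\{u\}\cup F(u)$
and
\begin{equation}\label{eq:compat}
\rho_{\sigma F}(h_*\gamma)=h_\sharp\rho_F(\gamma)
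\qquad\text{for all }\gamma\in\pi_1(\CC\setminus\Sigma_F,u).
\end{equation}
The family $F$ is \emph{controlled} if, for all but finitely many $u\in\Qb$,
compatibility with $F$ at $u$ is forced.
\end{de}

In \eqref{eq:compat} the same homeomorphism acts on the base and on the fiber. The
condition is unchanged if $\Sigma_F$ is replaced by a larger finite set, not
containing $u$, on which $h$ agrees with $\sigma$. A subfamily of a controlled family
is controlled.

\begin{thm}\label{thm:degree}
Every algebraic family is controlled.
\end{thm}

We begin with degree one, where we need the result at every base point.

\subsection{Linear families}\mbox{}

\begin{lem}\label{lem:linear}
Let $F$ be a linear family and $u\in\Qb\setminus\Sigma_F$. Then compatibility with
$F$ at $u$ is forced.
\end{lem}

\begin{proof}
We may assume that $\#F\ge3$, since otherwise $\Mod(F(u))$ is trivial. Let
$F^+=F\cup F(u)$. This family is obtained by adding, for each non-constant $f\in F$,
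the constant $f(u)$. Let $S=\Sigma_{F^+}\cup\{u,0,1\}$ and $L=F^+\cup S\cup\{x\}$. Let
$h$ be a $\sigma$-conjugacy of $L$, with $b$ and $b'$ as in
Definition~\ref{def:conj}. Then $h$ agrees with $\sigma$ on $S\cup F(u)$.

For each $\gamma\in\pi_1(\CC\setminus\Sigma_L,b)$ there is a loop $\gamma'$ with
$\rho_{\sigma L}(\gamma')=h_\sharp\rho_L(\gamma)$. Keeping only $\{x\}\cup S$, we get
from (M3) that $\gamma'=h_*\gamma$ in $\pi_1(\CC\setminus\sigma S,b')$. Keeping only
$F^+$, we obtain
\begin{equation}\label{eq:atb}
\rho_{\sigma F^+}(h_*\gamma)=h_\sharp\rho_{F^+}(\gamma)
\qquad\text{for all }\gamma\in\pi_1(\CC\setminus S,b).
\end{equation}
We have to move the base point from $b$ to $u$ and check that the homeomorphism
acting on the fiber is still $h$.

For $f\in F$, choose pairwise disjoint closed disks $\Delta_f$ centered at $f(u)$, and
pairwise disjoint closed disks $\Delta'_f$ centered at $\sigma(f(u))$. Choose a disk
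$D'$ centered at $\sigma u$, containing no other point of $\sigma S$, which each
$\sigma f$ maps into the interior of $\Delta'_f$. Then choose a disk $D$ centered at
$u$, with $h(D)\subset D'$, which each $f$ maps into the interior of $\Delta_f$. Let
$v\in D\setminus\{u\}$ and $v'=h(v)$, and let $\delta$ be a path from $b$ to $v$ in
$\CC\setminus S$. Using the transports of $F^+$ and $\sigma F^+$, put
\[
h_1=\tr_{h(\delta)}\circ\,h\circ\tr_\delta^{-1}.
\]
Then $h_1(f(v))=(\sigma f)(v')$ for $f\in F^+$, and \eqref{eq:atb} becomes
\begin{equation}\label{eq:atv}
\rho_{\sigma F^+}(h_*\gamma)=(h_1)_\sharp\rho_{F^+}(\gamma)
\qquad\text{for all }\gamma\in\pi_1(\CC\setminus S,v).
\end{equation}
Constants do not move during transport, so $h_1$ is isotopic to $h$ relative to
$F(u)$.

Let $\mu$ be the positive generator of $\pi_1(D\setminus\{u\},v)$. Then $h_*\mu$ is the
positive generator of $\pi_1(D'\setminus\{\sigma u\},v')$. Along $\mu$, the point
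$f(x)$ turns once around $f(u)$ for each non-constant $f\in F$. So $\rho_{F^+}(\mu)$ is
the product of the Dehn twists along the curves $\partial\Delta_f$, for these $f$.
The curves are essential and pairwise non-isotopic. Likewise,
$\rho_{\sigma F^+}(h_*\mu)$ is the product of the twists along the corresponding curves
$\partial\Delta'_f$.

Such a product determines its curves up to isotopy~\cite[\S3.3]{FM}, and each curve
is recognized by the marked points it encloses. By \eqref{eq:atv}, after an isotopy
of $h_1$ relative to $F^+(v)$, we may therefore assume that $h_1(\Delta_f)=\Delta'_f$
for all non-constant $f\in F$.

Let $\varepsilon$ be a path from $u$ to $v$ in $D$. The transports of $F$ along
$\varepsilon$ and of $\sigma F$ along $h(\varepsilon)$ can be chosen with supports in
these disks $\Delta_f$ and $\Delta'_f$ respectively. Put
\[
h_2=\tr_{h(\varepsilon)}^{-1}\circ\,h_1\circ\tr_\varepsilon.
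\]
Keeping only $F$ in \eqref{eq:atv} and moving the base point along $\varepsilon$, we
obtain \eqref{eq:compat} with $(h_2)_\sharp$ in place of $h_\sharp$. The
homeomorphisms $h_1$ and $h_2$ agree outside the disks $\Delta_f$, and both send
$f(u)$ to $\sigma(f(u))$. Each disk contains just one point of $F(u)$. By Alexander's
trick, $h_2$ is isotopic to $h_1$, hence to $h$, relative to $F(u)$.
\end{proof}

\subsection{Linear deformations}\mbox{}

The inductive step uses configurations $g_i(x)+y\,e_i(x)$ depending on two variables.
For fixed $x$ they are linear in $y$. If the points collide along graphs of
polynomials, the parameter space is itself the complement of a family.

\begin{lem}\label{lem:deform}
Let $(g_i,e_i)$, $1\le i\le m$, be distinct pairs of elements of $\Qb[x]$. Assume
that:
\begin{enumerate}
\item[(a)] whenever $e_i\ne e_j$, the quotient $\eta_{ij}=-(g_i-g_j)/(e_i-e_j)$ is a
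polynomial;
\item[(b)] three of the pairs are pairs of constants, and they are not collinear in
$\CC^2$.
\end{enumerate}
Let $H$ be the set of the $\eta_{ij}$, and let $w\in\Qb[x]\setminus H$. If
$H\cup\{w\}$ is controlled, then so is $F=\{g_i+we_i\mid1\le i\le m\}$.
\end{lem}

\begin{proof}
Let $S\subset\Qb$ be a finite set containing $\Sigma_{H\cup\{w\}}$, the roots of
$e_i-e_j$ when $e_i\ne e_j$, and the roots of $g_i-g_j$ when $e_i=e_j$ and $i\ne j$.
For $(x,y)\in Y=Y_{H,S}$, the $m$ numbers
\begin{equation}\label{eq:config}
g_i(x)+y\,e_i(x)
\end{equation}
are distinct. Indeed, the difference of two of them is $(e_i-e_j)(x)\,(y-\eta_{ij}(x))$
or $(g_i-g_j)(x)$. Taking $y=w(x)$ shows that $F$ has $m$ elements and that
$\Sigma_F\subset S$.

Let $u\in\Qb\setminus S$ be a point at which compatibility with $H\cup\{w\}$ is forced;
this excludes only finitely many points. Consider the linear family
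\[
E=\{g_i(u)+x\,e_i(u)\mid1\le i\le m\}.
\]
We have $\Sigma_E=H(u)$ and $E(w(u))=F(u)$. By (b), $E$ and its conjugates are not
isotrivial. By Lemma~\ref{lem:linear}, it is forced that $h$ agrees with $\sigma$ on
$S$, and that $(\sigma,h)$ is compatible both with $H\cup\{w\}$ at $u$ and with $E$ at
$w(u)$. We show that any such pair is compatible with $F$ at $u$.

Take $(u,w(u))$ as base point of $Y$. By (M2), the graph of $w$ gives a decomposition
\[
\pi_1(Y)=N\rtimes\pi_1(\CC\setminus S,u),\qquad N=\pi_1(\CC\setminus H(u),w(u)),
\]
with action $\rho_{H\cup\{w\}}$. The monodromy of the configuration \eqref{eq:config} is
a homomorphism
\[
R:\pi_1(Y)\longrightarrow\Mod(F(u)).
\]
It restricts to $\rho_E$ on $N$ and to $\rho_F$ on $\pi_1(\CC\setminus S,u)$. Applying
$\sigma$ to all the data, we define $Y'$, $N'$ and $R'$ in the same way.

Let $\Theta:\pi_1(Y)\to\pi_1(Y')$ be given by $h_*$ on each of the two factors.
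Compatibility with $H\cup\{w\}$ shows that it respects the actions, so it is an
isomorphism of groups. Compatibility with $E$ says that the two homomorphisms
\[
R_1=R'\circ\Theta\qquad\text{and}\qquad R_2=h_\sharp\circ R
\]
agree on $N$. As $N$ is normal, for $\omega\in\pi_1(Y)$ and $\nu\in N$ we have
\[
R_1(\omega)R_1(\nu)R_1(\omega)^{-1}=R_1(\omega\nu\omega^{-1})
=R_2(\omega\nu\omega^{-1})=R_2(\omega)R_1(\nu)R_2(\omega)^{-1}.
\]
Thus $R_2(\omega)^{-1}R_1(\omega)$ centralizes $R_1(N)$, which is the monodromy group of
$\sigma E$. By Lemma~\ref{lem:irr} this element is trivial, so $R_1=R_2$. The
restriction of this equality to $\pi_1(\CC\setminus S,u)$ is \eqref{eq:compat}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:degree}]
We argue by induction on the degree $d$ of $F$. The case $d\le1$ is
Lemma~\ref{lem:linear}. Let $d\ge2$, and assume that all families of degree less than
$d$ are controlled. We are free to enlarge $F$.

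Suppose first that $F=\{p,q_1,\dots,q_n\}$, where $\deg p=d$ and $\deg q_j<d$. For each
$j$, choose a root $a_j\in\Qb$ of $p-q_j$. Since $d\ge2$, after adding three
constants to $F$ we may assume that $q_j$ is the constant $p(a_j)$ for $j=1,2,3$, and
that these three points $(p(a_j),a_j)$ are not collinear. Apply
Lemma~\ref{lem:deform} to the pairs
\[
(p,x),\ (q_1,a_1),\ \dots,\ (q_n,a_n)
\]
and to $w=0$. The elements of $H$ are
\[
-\frac{p-q_j}{x-a_j}\qquad\text{and}\qquad-\frac{q_i-q_j}{a_i-a_j}\quad(a_i\ne a_j).
\]
They are non-zero polynomials of degree less than $d$. So $H\cup\{0\}$ is controlled
by the induction hypothesis, and $F$ is controlled.

Now let $F$ be any family of degree $d$. We may assume that it contains $0$, $1$ and
$x^d$. Write its elements as $g_i+c_ix^d$, with $c_i\in\Qb$ and $\deg g_i<d$. Apply
Lemma~\ref{lem:deform} to the pairs $(g_i,c_i)$ and to $w=x^d$. Condition (a) holds
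because the $c_i$ are constants. Condition (b) holds because $(0,0)$, $(1,0)$ and
$(0,1)$ are among the pairs. The family $H$ has degree less than $d$, so
$H\cup\{x^d\}$ is controlled by the first case. Hence $F$ is controlled.
\end{proof}

\subsection{Belyi polynomials}\mbox{}

We use Belyi's theorem in the following form, which is what the algorithm
of~\cite{Bel} produces; see also~\cite{Sch}. \emph{For every finite set
$T\subset\Qb$ there is a non-constant $\beta\in\QQ[x]$ such that $\beta(T)$ and the
critical values of $\beta:\CC\to\CC$ are contained in $\{0,1\}$.}

\begin{proof}[Proof of Theorem~\ref{thm:force}]
Take $\beta$ as above, and put $S=\beta^{-1}(\{0,1\})$. This set is $\GQ$-stable and
contains $T$, and $\beta:\CC\setminus S\to\CC\setminus\{0,1\}$ is a finite covering.
The family $F=\{\beta,0,1\}$ has rational coefficients, $\Sigma_F=S$, and
$\rho_F=\Push\circ\beta_*$. By Theorem~\ref{thm:degree}, there are a point $u$ and a
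linear family $L$ which forces compatibility with $F$ at $u$.

Let $h$ be a $\sigma$-conjugacy of $L$. It agrees with $\sigma$ on $S$; in particular
it preserves $S$ and fixes $0$ and $1$. By \eqref{eq:compat} and (M3),
\[
\Push(\beta_*h_*\gamma)=h_\sharp\Push(\beta_*\gamma)=\Push(h_*\beta_*\gamma)
\]
for all $\gamma\in\pi_1(\CC\setminus S,u)$, so $\beta_*h_*=h_*\beta_*$. As
$\CC\setminus\{0,1\}$ is aspherical, the maps $\beta\circ h$ and $h\circ\beta$ from
$\CC\setminus S$ to $\CC\setminus\{0,1\}$ are homotopic. The group $\Mod(\{0,1\})$ is
trivial, so $h\circ\beta$ is homotopic to $\beta$.

Lift a homotopy from $\beta\circ h$ to $\beta$ through the covering. It deforms $h$,
as a self-map of $\CC\setminus S$, to a deck transformation $a$. This transformation
is holomorphic and extends to an automorphism of $\CC$, so it is affine. Since $a$ and
$h$ act in the same way on peripheral classes, they agree on $S$. Thus $a$ fixes $0$
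and $1$, and it is the identity. It follows that $h$ and $\sigma$ fix $S$ pointwise.
By (M1), $h$ is isotopic to the identity relative to $S$, hence relative to $T$.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Example}\label{sec:example}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

The smallest instance of the reduction concerns a parabola and three horizontal
lines, $F=\{x^2,0,1,4\}$. We use the pairs $(x^2,x)$, $(0,0)$, $(1,1)$, $(4,2)$ and
$w=0$. The two families in the proof of Lemma~\ref{lem:deform} are
\[
H\cup\{0\}=\{0,-1,-2,-3,-x,-x-1,-x-2\},\qquad E=\{u^2+ux,\ 0,\ 1+x,\ 4+2x\}.
\]
Both are linear, and together they control the monodromy of $F$ at $u$.

Now let $K=\QQ(\lambda)$, where $\lambda^n=\lambda+1$ and $n\ge2$. This field has
degree $n$~\cite{Sel}, and its Galois closure has the symmetric group $S_n$ as Galois
group~\cite{Osa}. It has one real embedding if $n$ is odd and two if $n$ is even.
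Let $\A$ be the triangle formed by the graphs of $0$, $1$ and $x$. By
Theorem~\ref{thm:main} and Corollary~\ref{cor:places}, there is a combinatorics with
exactly $n$ realizations up to projective equivalence, which $\GQ$ permutes through
$S_n$. They have pairwise different oriented topological types, and they give exactly
$\lfloor n/2\rfloor+1$ fundamental groups, all with the same profinite completion.

For $n=5$, the set $T$ consists of $0$, $1$ and the five roots of $x^5-x-1$. The
polynomial $q=(x^5-x)^4$ maps $T$ to $\{0,1\}$, and its critical values are $0$ and
$256/3125$. So we may take
\[
\beta=\frac{3125^{3125}}{256^{256}\cdot2869^{2869}}\;q^{256}(1-q)^{2869},
\]
of degree $62500$. The five resulting arrangements have three different fundamental
groups, one for the real root and one for each pair of complex conjugate roots.

\end{document}
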